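\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{exmp}{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}

\begin{document}

\title[Artin Groups of Circuit Type]{Artin Groups of Circuit Type are Biautomatic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that an Artin group is biautomatic if every non-spherical
subdiagram of its Coxeter diagram contains a cycle or an infinite
label, and any two of these in the same component touch. The class
includes all groups of large type, and groups of arbitrarily high
dimension which are not of type FC. For an irreducible non-spherical
group $A$ in the class, we construct a lattice on which $A\times\ZZ$
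acts properly with finitely many orbits. Hence $A\times\ZZ$ is a Helly
group and a weak Garside group, which is new even in large type. We do
not settle the conjecture that all Artin groups are biautomatic.
\end{abstract}

\maketitle

\section{Introduction}

Brady and McCammond \cite{BM} proved that the three-generator Artin
groups of large type are biautomatic, and they conjectured the same
for every Artin group. Their proof depends on orienting the three
edges of the diagram cyclically. In this article we replace the
orientation by integer weights, and their $2$-complex by a lattice.
The resulting argument needs no bound on the dimension, and it applies
in the presence of spherical parabolic subgroups of every type.

Let $A$ be an Artin group with generators $\sigma_s$, for $s$ in a
finite set $S$, and labels $m_{st}\in\{2,3,\dots,\infty\}$. Its
\emph{diagram} $\Gamma$ has vertex set $S$ and an edge labelled
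$m_{st}$ whenever $m_{st}\geq 3$. Thus non-adjacent generators
commute, a convention which differs from that of \cite{BM}. A subset
$T\subseteq S$ generates a subgroup $A_T$, and it is \emph{spherical}
if its Coxeter group is finite. By a \emph{circuit} we mean a cycle in
$\Gamma$ or an edge labelled $\infty$. A spherical subset never
contains a circuit.

\begin{defn}
The group $A$ is of \emph{circuit type} if
\begin{enumerate}
\item[(C1)] every subset of $S$ containing no circuit is spherical, and
\item[(C2)] any two circuits in the same component of $\Gamma$ share a
vertex or are joined by an edge.
\end{enumerate}
\end{defn}

We will show that every Artin group of circuit type is biautomatic
(Theorem~\ref{main}). The weights define a grading on a zigzag
algebra, and $A$ acts on complexes of graded projective modules. To a
complex $V$ we attach the function which records the top degree of a
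morphism from $U$ to $V$, as $U$ varies. Direct sums of complexes give
maxima of functions, so these functions have joins for free. The main
point is that, after translation by a group element, each function is
determined exactly by finitely many integers (Lemmas~\ref{formula}
and~\ref{reduction}). Examples and a comparison with earlier work
appear in the last section.

\section{The Algebra}

Through Section~\ref{sec:lattice} we assume that $\Gamma$ is connected,
contains a circuit, and satisfies (C1). We replace each edge labelled
$\infty$ by two parallel edges, so that circuits become cycles. We write
$e\colon i\to j$ for an edge with a direction, and $\bar e$ for its
reverse.

\begin{lem}\label{weights}
There are integer weights $\omega(e)=-\omega(\bar e)$ such that the sum
of the weights around any cycle is non-zero, and such that an edge of
positive weight leaves every vertex.
\end{lem}

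\begin{proof}
Direct one cycle cyclically. Direct an edge out of each remaining
vertex so that it leads closer to this cycle, and direct the other edges
arbitrarily. In these directions, give the edges distinct powers of
$2$ as weights. A non-empty signed sum of distinct powers of $2$ is
non-zero.
\end{proof}

Fix such weights. Adjoin two new vertices $f$ and $o$, the
\emph{frames}, and join them to each other and to all of $S$ by edges
with label $3$ and weight $0$. The vertices of the enlarged diagram are
called \emph{colors}.

We use the zigzag algebra $Z$ of Heng and Licata \cite{HL}, in the
framed form of \cite[Section~2]{OAI-par}, taking $X=\emptyset$ there.
It is built from a semisimple rigid tensor category $\mathcal C$ with
finitely many simple objects $\ell$. If all labels lie in
$\{2,3,\infty\}$, there is only one $\ell$. We need the following
facts from \cite{OAI-par}.

\begin{enumerate}
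\item[(Z1)] The algebra $Z$ has a basis of idempotents, arrows and
tokens, of lengths $0$, $1$ and $2$. There is one primitive idempotent
$1_\alpha$ and one token in $1_\alpha Z1_\alpha$ for each pair
$\alpha=(i,\ell)$, and we call $i$ the color of $\alpha$. Each arrow
lies over an edge $e\colon i\to j$ and belongs to some
$1_\alpha Z1_\beta$, where $\alpha$ has color $i$ and $\beta$ has color
$j$. Given $e$ and $\alpha$, at least one such arrow exists. A product
of two arrows is zero unless they lie over opposite edges, in which case
it is a multiple of a token. The arrows and tokens span the radical,
and the radical annihilates the tokens.

\item[(Z2)] Put $P_\alpha=Z1_\alpha$. The group $A$ acts on the
homotopy category of bounded complexes of finitely generated graded
projective modules, by
\[
\sigma_sV=\Cone\Bigl(\bigoplus_\ell P_{s,\ell}\otimes 1_{s,\ell}V
\longrightarrow V\Bigr).
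\]
This is the product of the commuting twists along the $P_{s,\ell}$. Its
inverse is given by the dual construction, which also adjoins only
projectives of color $s$.

\item[(Z3)] For $H\in\mathcal C$ there is an additive functor $F_H$
which replaces $\ell$ by $\ell\otimes H$. It preserves colors and
lengths, and it commutes with the action of $A$.

\item[(Z4)] If $T\subseteq S$ is spherical, then the pairs $\alpha$ with
colors in $T$, and the arrows between them, form a disjoint union of
diagrams of types $A$, $D$ and $E$. Reduced words in $T$ lift to reduced
words there, and the longest element lifts to the longest element.

\item[(Z5)] If $gP_{f,\ell}\simeq P_{f,\ell}$ for all $\ell$, then
$g=1$.
\end{enumerate}
The last statement is the case $X=\emptyset$ of the stabilizer theorem
$H(S,1)=A_X$ of \cite{OAI-par}.

Give an arrow over $e$ the weight $\omega(e)$, and give idempotents and
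tokens weight $0$. This is a second grading of $Z$.

\begin{lem}\label{graded}
Statements {\rm(Z2)} and {\rm(Z3)} hold for complexes graded by both
length and weight. This remains so if the edges at the frames are
given other weights.
\end{lem}

\begin{proof}
Opposite arrows have opposite weights, so multiplication and the
Frobenius trace of $Z$ are homogeneous. Hence so are the twists
$B_\alpha$ along the $P_\alpha$, their inverses, and the cancellations
showing that these are inverse. Twists at non-adjacent pairs commute
as before. If $\alpha$ and $\beta$ are joined by one arrow in each
direction, then $B_\alpha P_\beta$ and $B_\beta^{-1}P_\alpha$ are both
cones on the arrow from $\alpha$ to $\beta$, so they agree up to a
shift. The twist along a complex is unaffected by shifts. Therefore
$B_\alpha B_\beta B_\alpha^{-1}\simeq B_\beta^{-1}B_\alpha B_\beta$,
which is the braid relation, and the relations of $A$ follow by (Z4).
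Finally, $F_H$ and the isomorphisms commuting it with the cones in (Z2)
come from morphisms of $\mathcal C$, which have weight zero.
\end{proof}

From now on a \emph{complex} is a bounded complex of finitely generated
projectives, graded by length and weight. We always replace it by its
minimal model, whose differential $d$ has entries in the radical, and we
choose a homogeneous generator for each indecomposable summand. The
\emph{degree} $|x|$ of a homogeneous element is the sum of its cochain
degree, its length and its weight. The differential raises degree by
$1$. So if $dx$ has a component $px'$, where $x$ and $x'$ are
generators, then
\begin{equation}\label{step}
|x'|=
\begin{cases}
|x|-\omega(e)&\text{if $p$ is a combination of arrows over $e$,}\\
|x|-1&\text{if $p$ is a multiple of a token.}
\end{cases}
\end{equation}
By (Z2), an element of $A_T$ does not change the number or the degrees
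of the generators whose colors lie outside $T$. We write $V\{n\}$ for
$V$ with all weights raised by $n$.

\section{Reduced Complexes}

Let $H^m(U,V)$ be the cohomology in degree $m$ of the complex of all
module maps from $U$ to $V$, and put
\[
\delta(U,V)=\max\{m : H^m(U,V)\neq 0\}.
\]
Here and below an empty maximum is $-\infty$. We have
$\delta(gU,gV)=\delta(U,V)$, and $\delta$ turns direct sums into maxima.

Let $G$ be the direct sum of the $P_{s,\ell}$ with $s\in S$, generated
in degree zero. A complex is \emph{standard} if it is a non-empty
finite direct sum of complexes $gG\{n\}$. For any complex $U$, any
standard complex $V$ and any color $i$, define
\begin{align*}
\nu_i(U)&=\max\{-|x| : x\text{ is a generator of $U$ of color $i$}\},\\
\lambda_i(V)&=\max\{|y| : y\text{ is a generator of $V$ of color $i$}\},\\
\kappa_i(V)&=\max_\ell\,\delta(P_{i,\ell},V),\\
c_i(V)&=1+\max_{e\colon i\to j}\bigl(\lambda_j(V)+\omega(e)\bigr).
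\end{align*}
We have $\lambda_i=-\infty$ at the frames. For $s\in S$ the number
$\lambda_s$ is finite, because $g$ acts invertibly on the Grothendieck
group of complexes with colors in $S$. Hence every $c_i$ is finite.

\begin{lem}\label{labels}
If $V$ is standard, then for every $\ell$ the maximum $\lambda_s(V)$ is
attained by a generator of type $(s,\ell)$, and
$\kappa_i(V)=\delta(P_{i,\ell},V)$.
\end{lem}

\begin{proof}
The complex $F_HG$ is a sum of summands of $G$. By (Z3), $F_HV$ is
therefore a summand of a sum of copies of $V$. Given $\ell$ and
$\ell'$, choose $H$ so that $\ell\otimes H$ contains $\ell'$. The
functor $F_H$ preserves minimality and degrees, so each degree in which
$V$ has a generator of type $(s,\ell)$ also carries one of type
$(s,\ell')$. Duality in $\mathcal C$ makes $F_{H^*}$ adjoint to $F_H$,
so
\[
\delta(P_{i,\ell'},V)\leq\delta(F_HP_{i,\ell},V)
=\delta(P_{i,\ell},F_{H^*}V)\leq\delta(P_{i,\ell},V).\qedhere
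\]
\end{proof}

\begin{lem}\label{upper}
Let $V$ be standard and put $m=\max_i\bigl(\nu_i(U)+\kappa_i(V)\bigr)$.
Then
\[
\delta(U,V)\leq m\qquad\text{and}\qquad
\delta(U,V)\leq\delta(U,G)+\max_s\lambda_s(V).
\]
If $m$ is finite and $U_0\subseteq U$ is a subcomplex spanned by
generators, then the restriction $H^m(U,V)\to H^m(U_0,V)$ is onto.
\end{lem}

\begin{proof}
Filter $U$, respectively $V$, by cochain degree, and use the long exact
sequences. This gives the two inequalities. It also gives
$H^{m+1}(U/U_0,V)=0$, and hence the last statement.
\end{proof}

\begin{defn}
Let $V$ be standard. A color $i$ is \emph{outer} if
$c_i\geq\lambda_i+2$, and \emph{inner} otherwise. Thus the frames are
outer, and $s$ is inner exactly when $\lambda_j+\omega(e)\leq\lambda_s$
for every edge $e\colon s\to j$. We say that $V$ is \emph{reduced} if
$\kappa_s=\lambda_s+1$ for every inner color $s$.
\end{defn}

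A function $\mu\colon T\to\ZZ$ is \emph{balanced} if
$\mu_s=\mu_t+\omega(e)$ for every edge $e\colon s\to t$ within $T$.
Every forest carries such a function.

\begin{lem}\label{colors}
Let $V$ be standard.
\begin{enumerate}
\item[(a)] If $\alpha$ has outer color $i$, then $\kappa_i=c_i$. Moreover,
some class of degree $c_i$ in the cohomology of $1_\alpha V$ has no
representative in the span of the token multiples of generators.
\item[(b)] The set of inner colors is spherical, and $\lambda$ is
balanced on it.
\item[(c)] Let $J\subseteq S$ be non-empty. Suppose that
$\lambda_j+\omega(e)\leq\lambda_s$ for all $s\in J$ and all
$e\colon s\to j$, with strict inequality when $j\notin J$. Then
$\kappa_s\geq\lambda_s+2$ for some $s\in J$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The complex $\Hom(P_\alpha,V)=1_\alpha V$ is spanned by generators,
by arrow multiples of generators, and by token multiples of generators.
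Their degrees are at most $\lambda_i$, $c_i$ and $\lambda_i+2$
respectively. So nothing lies above degree $c_i$. By (Z1) and
Lemma~\ref{labels} there is an arrow multiple of degree $c_i$, and it is
necessarily a cycle. There are no generators in degree $c_i-1$, so every
boundary in degree $c_i$ is a combination of token multiples. This
proves (a).

(b) For an edge between two inner colors, the inequalities in the two
directions force equality. So $\lambda$ is balanced on the inner colors.
By Lemma~\ref{weights} they contain no circuit, and (C1) applies.

(c) Among the generators $y$ with color $s\in J$ and $|y|=\lambda_s$,
choose one of least cochain degree. Suppose that $y$ occurs in $dy'$.
The coefficient is not a token, since then $|y'|=\lambda_s+1$ by
\eqref{step}. So it lies over some $\bar e$ with $e\colon s\to j$, and
$|y'|=\lambda_s-\omega(e)\geq\lambda_j$. This forces $j\in J$ and
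$|y'|=\lambda_j$, contrary to the choice of $y$. Thus $y$ occurs in no
differential. Its token multiple is then a cycle of degree
$\lambda_s+2$ which is not a boundary.
\end{proof}

The next lemma is the heart of the argument. A reduced complex may be
very complicated, but $\delta$ sees only the integers $\kappa_i$.

\begin{lem}\label{formula}
If $V$ is reduced, then for every non-zero complex $U$,
\[
\delta(U,V)=\max_i\bigl(\nu_i(U)+\kappa_i(V)\bigr).
\]
\end{lem}

\begin{proof}
By Lemma~\ref{colors}(a) and the definitions, every color $j$ satisfies
\begin{equation}\label{red}
\kappa_j\geq c_j\qquad\text{and}\qquad\kappa_j>\lambda_j .
\end{equation}
Let $m$ be the right side of the formula. Call a generator $x$ of $U$,
of color $i$, \emph{extreme} if $\kappa_i-|x|=m$. Choose an extreme
generator $x$ of greatest cochain degree, and let $i$ be its color. Let
$U_1$ be the subcomplex spanned by all generators of greater cochain
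degree. None of these is extreme. By Lemma~\ref{upper}, it suffices to
find a subcomplex $U_0$, spanned by generators, with $H^m(U_0,V)\neq0$.

Suppose first that $i$ is inner, and that a generator $x'$ occurs in
$dx$. A token coefficient would give $\kappa_i-|x'|=m+1$, which is
impossible. If the coefficient lies over $e\colon i\to j$, then
\[
\kappa_j\geq c_j\geq 1+\lambda_i-\omega(e)=\kappa_i-\omega(e).
\]
By \eqref{step} we get $\kappa_j-|x'|\geq m$. So $x'$ is extreme, which
is also impossible. Hence $dx=0$, and we may take $U_0=Zx$ by
Lemma~\ref{labels}.

Suppose now that $i$ is outer. Let $U_0$ be spanned by $x$ and $U_1$,
and consider the exact sequence
\[
H^{m-1}(U_1,V)\longrightarrow H^m(U_0/U_1,V)\longrightarrow H^m(U_0,V).
\]
Evaluation at $x$ identifies the middle term with the cohomology of
$1_\alpha V$ in degree $\kappa_i$, where $\alpha$ is the type of $x$.
Let $\phi\colon U_1\to V$ be a cocycle of degree $m-1$. A generator $x'$
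of $U_1$, of color $j$, is not extreme, so $\phi(x')$ has degree
\[
|x'|+m-1\geq\kappa_j>\lambda_j .
\]
Therefore $\phi(x')$ lies in the radical of $V$. The connecting map
sends $\phi$ to the class of $\pm\phi(dx)$. This element lies in the
square of the radical, so it is a combination of token multiples. By
Lemma~\ref{colors}(a) the connecting map is not onto, and so
$H^m(U_0,V)\neq0$.
\end{proof}

By Lemma~\ref{weights}, every color is outer for $G$. So $G$ is reduced,
with $\kappa_s(G)\geq2$ for $s\in S$ and $\kappa_f(G)=1$.

\begin{lem}\label{anchor}
For all $g\in A$ and $s\in S$ we have $\lambda_s(gG)\geq0$.
\end{lem}

\begin{proof}
For this proof only, give the edges $f\to t$ with $t\in S\setminus\{s\}$
the weight $-N$, where $N>0$. This changes neither the degrees of the
generators of $gG$, nor the fact that $G$ is reduced with
$\kappa_f(G)=1$. The complex $g^{-1}P_{f,\ell}$ has a generator of color
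$f$ in degree zero. By Lemmas~\ref{colors}(a) and~\ref{formula},
\[
c_f(gG)=\delta(P_{f,\ell},gG)=\delta(g^{-1}P_{f,\ell},G)\geq 1 .
\]
Thus either $\lambda_s(gG)\geq 0$, or $\lambda_t(gG)\geq N$ for some
$t$. The second alternative fails for large $N$.
\end{proof}

\section{Reduction}

For a standard complex $V$, let $t_V$ be the function
$U\mapsto\delta(U,V)$ on non-zero complexes. We write $\|\cdot\|$ for
the supremum norm. The function $t_G$ is finite by Lemma~\ref{formula}.
Lemma~\ref{upper}, applied to $gG$ and to $g^{-1}G$, shows that
$\|t_{gG}-t_G\|$ is finite. Hence $\|t_V-t_G\|$ is finite for every
standard $V$, and
\begin{equation}\label{triangle}
\|t_{gV}-t_G\|\leq\|t_V-t_G\|+\|t_{gG}-t_G\|.
\end{equation}

We need one result about finite type, due to Brav and Thomas
\cite[Section~3]{BT}; see also \cite{LQ}. Take the zigzag algebra of a
diagram of type $A$, $D$ or $E$, graded by length only, and let $Q$ be
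the sum of its indecomposable projectives. If a non-trivial positive
braid $\beta$ has $k$ factors in its Garside normal form, then
$\delta(Q,\beta Q)=k+2$. In particular, $\delta(Q,\beta Q)$ tends to
infinity with the word length of $\beta$.

\begin{lem}\label{spherical}
Let $V$ be standard, let $T$ be spherical, and let $\mu$ be balanced on
$T$. There is an element $u\in A_T$ with $\kappa_s(uV)=\mu_s$ for all
$s\in T$. Its word length can be bounded in terms of $\|t_V-t_G\|$ and
$\max_s|\mu_s|$.
\end{lem}

\begin{proof}
Put $Q_s=\bigoplus_\ell P_{s,\ell}\{\mu_s\}$ and
$Q=\bigoplus_{s\in T}Q_s$, so that $\delta(Q_s,V)=\kappa_s(V)-\mu_s$.
Define the \emph{height} of a generator $y$ of color $s\in T$ to be
$|y|-\mu_s$. Since $\mu$ is balanced, \eqref{step} shows that for
distinct $s,t\in T$ all generators of $\sigma_t^{\pm1}Q_s$ have height
$0$. The complex $\sigma_s^{\pm1}Q_s$ is a shift of $Q_s$ with
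generators of height $\pm1$. By Lemma~\ref{upper}, if all generators of
$U$ have colors in $T$ and heights at least $h$, then
$\delta(U,V)\leq\delta(Q,V)-h$.

Let $\Delta$ be the Garside element of $A_T$. For each $s\in T$ it has a
positive expression ending in $\sigma_s$. Positive elements do not lower
the minimum height, so all generators of $\Delta Q$ have height at least
$1$. Hence
\[
\delta(Q,\Delta^{-1}V)=\delta(\Delta Q,V)\leq\delta(Q,V)-1 .
\]
Applying $\Delta^{-1}$ a bounded number of times, we reach a complex
$V_1$ with $\delta(Q,V_1)\leq0$.

Starting from $V_1$, we now repeat the following move. If the current
complex $V'$ has $\delta(Q_t,V')<0$ for some $t\in T$, replace it by
$\sigma_tV'$. This raises $\delta(Q_t,V')$ by $1$. For $s\neq t$ we have
\[
\delta(Q_s,\sigma_tV')=\delta(\sigma_t^{-1}Q_s,V')\leq\delta(Q,V').
\]
So the inequality $\delta(Q,V')\leq0$ persists.

Let $v$ be the positive word applied so far. The complex $Q$ is a sum of
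shifted summands of $G$. By \eqref{triangle}, there is therefore a
bounded number $N$ with $\delta(U,V_1)\geq\delta(U,Q)-N$ for all $U$.
It follows that
\[
0\geq\delta(Q,vV_1)=\delta(v^{-1}Q,V_1)\geq\delta(Q,vQ)-N .
\]
Because $\mu$ is balanced, the arrows define maps of degree $1$ between
the summands of $Q$, just as in the grading by length. By (Z4) and the
theorem of Brav and Thomas, the length of $v$ is bounded in terms of
$N$. So the process stops, and then $\delta(Q_s,V')=0$ for all $s\in T$.
\end{proof}

\begin{lem}\label{reduction}
If $V$ is standard, then $gV$ is reduced for some $g\in A$. For each
$n$ there is a finite set $E_n\subseteq A$ from which $g$ can be chosen
whenever $\|t_V-t_G\|\leq n$ and $G\{-n\}$ is a summand of $V$.
\end{lem}

\begin{proof}
Let $T$ be the set of inner colors of $V$. By Lemmas~\ref{colors}(b)
and~\ref{spherical}, there is $u\in A_T$ with
$\kappa_s(uV)=\lambda_s(V)+1$ for all $s\in T$. Outside $T$ the numbers
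$\lambda_i$ are unchanged.

We claim that none of them has increased. Otherwise, let $J\subseteq T$
be the set on which $\lambda_s(uV)-\lambda_s(V)$ takes its largest
value, which is positive. Since $J$ consists of inner colors of $V$, it
satisfies the hypothesis of Lemma~\ref{colors}(c) for $uV$. So for some
$s\in J$ we have $\kappa_s(uV)\geq\lambda_s(uV)+2>\lambda_s(V)+1$, a
contradiction.

If $\lambda(uV)=\lambda(V)$, then $uV$ has the same inner colors as $V$,
and it is reduced. If not, the integer $\sum_{s\in S}\lambda_s$ has
decreased, and we repeat the step. By Lemma~\ref{anchor} this integer is
bounded below on the orbit of $V$, so the process ends.

Under the additional hypotheses we begin with $\lambda_s\leq n$, because
$1+\max_s\lambda_s=\kappa_f\leq 1+n$. By Lemma~\ref{anchor} we have
$\lambda_s\geq-n$ throughout. So there are at most $2n|S|+1$ steps. By
Lemma~\ref{spherical} and \eqref{triangle}, induction on the number of
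steps bounds the length of each $u$ in terms of $n$.
\end{proof}

\section{The Lattice}\label{sec:lattice}

Let $\LL$ be the set of functions $t_V$ with $V$ standard, ordered
pointwise. It is closed under maxima and under the addition of integers.
The group $A\times\ZZ$ acts on it by $(g,n)\,t_V=t_{gV}+n$. This action
preserves the order and the distance $\|t-t'\|$.

\begin{lem}\label{finite}
For each $n$, only finitely many $t\in\LL$ satisfy $\|t-t_G\|\leq n$.
\end{lem}

\begin{proof}
Write $t=t_V$. Adding the summand $G\{-n\}$ to $V$ does not change $t$.
By Lemma~\ref{reduction}, $gV$ is then reduced for some $g\in E_n$. The
integers $\kappa_i(gV)$ are values of $t_{gV}$, so by \eqref{triangle}
they are bounded in terms of $n$. By Lemma~\ref{formula}, these integers
and $g$ determine $t$.
\end{proof}

\begin{lem}\label{stabilizer}
The stabilizer of $t_G$ in $A\times\ZZ$ is trivial.
\end{lem}

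\begin{proof}
Suppose that $t_{gG}+n=t_G$. Evaluating at $P_{f,\ell}$ gives
$\max_s\lambda_s(gG)+n=0$, so $n\leq0$ by Lemma~\ref{anchor}. The same
applies to the inverse of $(g,n)$, so $n=0$.

Put $U=gP_{f,\ell}$. Then $\delta(U,G)=\delta(U,gG)=1$. Since
$\kappa_s(G)\geq2$, Lemma~\ref{formula} shows that every generator of
$U$ with color in $S$ has degree at least $1$. The only other generator
is that of $P_{f,\ell}$, in degree $0$. The edges at $f$ have weight
zero, so by \eqref{step} the differential cannot connect this generator
to the others. But $U$ is indecomposable, so $U\simeq P_{f,\ell}$. This
holds for all $\ell$, and (Z5) gives $g=1$.
\end{proof}

Condition (C2) is needed only for the following lemma.

\begin{lem}\label{cofinite}
If $\Gamma$ satisfies {\rm(C2)}, then $A\times\ZZ$ has finitely many
orbits in $\LL$.
\end{lem}

\begin{proof}
In this proof, \emph{bounded} means bounded in terms of $\Gamma$ and
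$\omega$, and $w$ denotes the largest weight. By Lemma~\ref{finite}, it
is enough to move a given $t_V$ to within a bounded distance of $t_G$.
By Lemma~\ref{reduction} and a shift, we may assume that $V$ is reduced
and that $\max_s\lambda_s(V)=0$.

Start at a vertex where $\lambda_s=0$. Let $J$ be the set of vertices
which can be reached from it along edges $e\colon s\to t$ satisfying
$\lambda_t+\omega(e)\geq\lambda_s$. Then $J$ is connected, and $\lambda$
is bounded on $J$. We claim that $J$ contains a circuit. If not, choose
a balanced function $\mu$ on $J$, and let $J_0\subseteq J$ be the set on
which $\lambda-\mu$ is largest. Then $J_0$ satisfies the hypothesis of
Lemma~\ref{colors}(c), and in particular its colors are inner. The
conclusion of that lemma contradicts the assumption that $V$ is reduced.

Let $K$ be the set of vertices of $S$ which are neither in $J$ nor
adjacent to $J$. By (C2) and (C1), $K$ is spherical. Every color
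$r\notin K$, including the frames, has a neighbor in $J$. By
\eqref{red}, the numbers $\kappa_r(V)$ with $r\notin K$ are therefore
bounded below.

Choose a bounded balanced function $\mu$ on $K$ with all values greater
than $w$. By Lemma~\ref{spherical}, there is $u\in A_K$ such that
$V'=uV$ has $\kappa_s(V')=\mu_s$ for all $s\in K$. Outside $K$ we still
have $\lambda_r(V')\leq0$. On $K$ we have $\lambda_s(V')\leq\mu_s$.
Otherwise Lemma~\ref{colors}(c), applied to the subset of $K$ on which
$\lambda(V')-\mu$ is largest, would give $\kappa_s(V')>\mu_s$ for some
$s$. By Lemma~\ref{upper}, $t_{V'}-t_G$ is thus bounded above. In
particular, there is a bounded number $N\geq0$ with $\kappa_i(V')\leq N$
for every color $i$.

It remains to bound $t_{V'}-t_G$ below. By Lemma~\ref{formula}, $t_G(U)$
differs from $\max_i\nu_i(U)$ by a bounded amount. For $r\notin K$ the
same lemma gives
\begin{equation}\label{outside}
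\delta(U,V')=\delta(u^{-1}U,V)\geq\nu_r(u^{-1}U)+\kappa_r(V)
=\nu_r(U)+\kappa_r(V).
\end{equation}
Put $m=\max_{s\in K}(\nu_s(U)+\mu_s)$. If $m\leq\nu_r(U)+N+w$ for some
$r\notin K$, then \eqref{outside} gives the required bound.

Suppose instead that $m>\nu_r(U)+N+w$ for all $r\notin K$. Then $m$ is
the number appearing in Lemma~\ref{upper} for $U$ and $V'$. Among the
generators $x$ of $U$ with color $s\in K$ and $\mu_s-|x|=m$, choose one
of greatest cochain degree. We use \eqref{step} to examine $dx$. A token
component would contradict the definition of $m$. A component with
another color in $K$ would contradict the choice of $x$, since $\mu$ is
balanced. A component with color $r\notin K$ would give
$\nu_r(U)\geq m-\mu_s-w\geq m-N-w$. So $dx=0$, and Lemma~\ref{upper}
with $U_0=Zx$ yields $\delta(U,V')=m\geq\max_i\nu_i(U)$.
\end{proof}

\section{The Main Result}

A connected graph is \emph{Helly} if every family of pairwise
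intersecting balls has a common vertex. A group is Helly if it acts
properly and cocompactly on a locally finite Helly graph. We use two
general theorems. Helly groups are biautomatic \cite{CCGHO}, and the
quotient of a biautomatic group by a central subgroup is biautomatic
\cite{Mosher}.

\begin{thm}\label{lattice}
Let $A$ be an irreducible non-spherical Artin group of circuit type.
Then $\LL$ is a lattice with finite intervals, and $A\times\ZZ$ acts on
it with finite stabilizers and finitely many orbits. The group
$A\times\ZZ$ is Helly.
\end{thm}

\begin{proof}
Any two elements of $\LL$ are a finite distance apart. So by
Lemma~\ref{finite}, all metric balls and all intervals are finite. Joins
are given by maxima. Any $t,t'\in\LL$ have a common lower bound $b=t-n$.
Their meet is the join of the finitely many common lower bounds lying
above $b$. Indeed, any common lower bound $b'$ lies below $b\vee b'$,
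which is one of these. The action is proper by Lemmas~\ref{finite}
and~\ref{stabilizer}, and it has finitely many orbits by
Lemma~\ref{cofinite}.

Make $\LL$ into a locally finite graph by joining $t$ to $t'$ when
$\|t-t'\|=1$. If $\|t-t'\|=k\geq1$, then the element
\[
\bigl(t'\wedge(t+1)\bigr)\vee(t-1)
\]
is within distance $1$ of $t$ and within distance $k-1$ of $t'$. So the
graph is connected, its metric is $\|t-t'\|$, and its balls are the
intervals $[t-r,t+r]$. If finitely many intervals $[a_p,b_p]$ intersect
pairwise, then $a_p\leq b_q$ for all $p$ and $q$, so all of them contain
$\bigvee_pa_p$. Since balls are finite, this proves that the graph is
Helly.
\end{proof}

\begin{thm}\label{main}
Every Artin group of circuit type is biautomatic.
\end{thm}

\begin{proof}
The group is the direct product of the Artin groups of the components
of its diagram, and a finite direct product of biautomatic groups is
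biautomatic \cite{ECHLPT}. Spherical factors are biautomatic by
\cite{Charney}. For any other factor $A$, Theorem~\ref{lattice} and
\cite{CCGHO} show that $A\times\ZZ$ is biautomatic. By \cite{Mosher}, so
is $A$.
\end{proof}

\begin{rem}
Artin groups are torsion-free by \cite{OAI-kpi}, so the action in
Theorem~\ref{lattice} is free. Together with the automorphism
$t\mapsto t+1$, the lattice $\LL$ is a Garside lattice in the sense of
\cite{HH-lattices}. Thus $A\times\ZZ$ is a weak Garside group, that is,
a vertex group of a Garside groupoid of finite type. The Garside normal
form from $t$ to $t'\geq t$ is the path $k\mapsto(t+k)\wedge t'$.
\end{rem}

\section{Examples and Further Cases}

\begin{exmp}
In large type, where all $m_{st}\geq3$, the diagram is a complete graph
and both conditions hold. More generally, they hold in almost large
type \cite{HO-systolic}. There, no three generators with pairwise finite
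labels include a commuting pair, so a connected subset without circuits
has at most two vertices. There is also no square of commutation
relations, which gives (C2). Huang and Osajda proved biautomaticity for
these groups by showing that they are systolic. To our knowledge, the
Helly and weak Garside properties of $A\times\ZZ$ were not known in
large type in general.
\end{exmp}

\begin{exmp}
Take any connected spherical diagram with at least two vertices, such as
$A_n$, $D_n$, $E_8$ or $H_4$. Replace one vertex $v$ by $k\geq2$ copies.
Join each copy to the neighbors of $v$ with the original labels, and
join the copies to one another with arbitrary finite labels $m\geq3$. A
connected subset without circuits is either part of a copy of the
original diagram, or an edge between two copies of $v$. Every circuit
passes through a copy of $v$. So the group is of circuit type. It is not
of type FC, since the diagram contains a triangle with finite labels,
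and its dimension is at least the rank of the original diagram.
\end{exmp}

\begin{exmp}
The only tree with at most five vertices and all labels $3$ which is not
spherical is $\widetilde D_4$. Hence, with the possible exception of
$\widetilde D_4$, every Artin group with at most five generators and
labels in $\{2,3\}$ is biautomatic. Similarly, every Artin group with at
most four generators and labels in $\{2,3,\infty\}$ is biautomatic.
\end{exmp}

Biautomaticity was previously established for spherical type by Charney
\cite{Charney}, for extra-large type by Peifer \cite{Peifer}, and for
almost large type and type FC by Huang and Osajda
\cite{HO-systolic,HO-helly}. The work closest to ours is that of Haettel
and Huang \cite{HH-garside}, which follows Haettel's treatment of type
$\widetilde A_n$ \cite{Haettel}. The idea of looking for a Garside
structure on $A\times\ZZ$ is theirs. They obtain one when the diagram is
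a single cycle with spherical proper subdiagrams, and for certain
gluings of such cycles and spherical pieces, subject to an orientation
condition related to that of \cite{BM}. Theorem~\ref{lattice} needs no
orientation condition, and it allows circuits to overlap freely.

The method also has several sources. Reading Garside structures from
extreme degrees goes back to \cite{BT,LQ}. Licata \cite{Licata} varied
the grading of a zigzag algebra to obtain different metrics on a free
group, and a grading which winds around the cycle of $\widetilde A_n$
appears in \cite{GTW}. The descent in Lemma~\ref{reduction} is a max-plus
analogue of the harmonic heights of \cite{OAI-kpi}. Closing a family of
distance-like functions under maxima is in the spirit of injective hulls
\cite{Lang}.

Our argument falls short of the conjecture of Brady and McCammond in
two ways. First, weights on a tree can be removed by shifting the
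projectives, so they give no control over a non-spherical tree with
finite labels, such as $\widetilde E_8$. Second, two commuting circuits
may sit at unrelated degrees, and then the proof of Lemma~\ref{cofinite}
breaks down. Groups of type FC satisfy (C1), and they are biautomatic
whether or not they satisfy (C2) \cite{HO-helly}. This suggests the
following case of the conjecture as the next one to attack.

\begin{conj}
An Artin group is biautomatic if every non-spherical subset of its
generators contains a circuit.
\end{conj}

\end{document}
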